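\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Percolation of averages in the oriented Poisson model:\\ the near-supercritical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stack $n$ independent Poisson processes on a $d$-dimensional torus of side $n$, and join each point to all points of the next layer, cyclically. The weight of an edge is half its squared length plus an i.i.d.\ mark carried by its tail. We ask what fraction of the points can be covered by a path whose average weight exceeds the critical value by at most $\eta$. In the mean-field model, Ding and Goswami showed that this fraction is $\exp(-\Theta(\eta^{-1/2}))$. We prove that in the plane ($d=1$) it is $\eta^{1+o(1)}$, for every mark distribution with a bounded density and finite moments. This is the exponent predicted by Kardar and Nelson for disjoint lines in a random medium, and the proof uses no exact solvability. In every dimension the fraction is at least $\eta^{d+o(1)}$. If the marks have a stretched exponential lower tail, it is at most $\eta^{cd-1}$ along a sequence $\eta\to0$, where $c>0$ does not depend on $d$. For such marks, percolation of averages therefore has no upper critical dimension.
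\end{abstract}

\section{Introduction}

Fix $d\ge1$ and a real random variable $\xi$ which has a bounded density $\varphi$ and finite moments of all orders. For each $t\in\Z/n\Z$ take an independent Poisson process of intensity one on the torus $(\R/n\Z)^d$, called \emph{layer $t$}, and give each point $u$ an independent copy $\xi_u$ of $\xi$, called its \emph{mark}. Let $\mathcal W_n$ be the oriented graph with an edge from every point $u$ of layer $t$ to every point $v$ of layer $t+1$, of weight
\[
W_{(u,v)}=\xi_u+\tfrac12|u-v|^2 .
\]
We call this the \emph{oriented Poisson model}. It lives in $d+1$ dimensions and has about $n^{d+1}$ vertices. For an oriented self-avoiding path $\pi$, let $len(\pi)$ be its number of edges and $A(\pi)$ their average weight, and set
\[
L(n,\lambda)=\max\{len(\pi): A(\pi)\le\lambda\}.
\]
Let $\lambda_c$ be the asymptotic weight per edge of the lightest path in the infinite system, defined in \eqref{eq-lambda} below. Our main result identifies the near-supercritical exponent in the plane.

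\begin{theorem}\label{thm-plane}
Let $d=1$. For every $\eps>0$ there is $\eta^*>0$ such that for all $0<\eta\le\eta^*$,
\[
\lim_{n\to\infty}\P\big(n^2\eta^{1+\eps}\le L(n,\lambda_c+\eta)\le n^2\eta^{1-\eps}\big)=1 .
\]
\end{theorem}

Our second result describes how the exponent depends on the dimension.

\begin{theorem}\label{thm-dim}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] If $\lambda<\lambda_c$, then $L(n,\lambda)/n^{d+1}\to0$ in probability.
\item[(b)] For every $\eps>0$ and all sufficiently small $\eta>0$,
\[
\lim_{n\to\infty}\P\big(L(n,\lambda_c+\eta)\ge n^{d+1}\eta^{d+\eps}\big)=1 .
\]
\item[(c)] Suppose that $\P(\xi\le-u)\ge \exp(-u^\alpha)$ for some $0<\alpha<1$ and all large $u$. If $0<\beta<(2^{-\alpha}-\frac12)d-\frac23$, then there are arbitrarily small $\eta>0$ such that
\[
\lim_{n\to\infty}\P\big(L(n,\lambda_c+\eta)\le n^{d+1}\eta^{\beta}\big)=1 .
\]
\end{enumerate}
\end{theorem}

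For example, if $-\xi$ is log-normal then (c) applies with every $\alpha$, and the exponent, defined as an upper limit, lies between $d/2-2/3$ and $d$. It is finite in each dimension but never settles at a mean-field value.

Percolation of averages was introduced by Aldous \cite{Ald98} on the complete graph with exponential weights, where the threshold is $1/\mathrm e$. A cavity computation led him to predict that the covered fraction is of order $\eta^3$ \cite{Ald05}. Ding \cite{Ding} determined the critical window, and Ding and Goswami \cite{DG} proved that the fraction is in fact $\exp(-\Theta(\eta^{-1/2}))$. Thus the mean-field exponent is infinite, and it gives no candidate for the exponent in finite dimensions. Theorem~\ref{thm-dim} reconciles the two settings: the essential singularity is absent for each $d$, and under the hypothesis of (c) the exponent diverges linearly in $d$.

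The finite-dimensional problem was posed by Aldous and Krikun \cite{AK} for paths through Poisson points. Their first open problem asks for the existence of a scaling exponent, or for bounds on it. They suggested that the value $3$ might persist in Euclidean space, and they also simulated an oriented variant. Our theorems address their question for the oriented model above, where the exponent is $1$ in the plane and at most $2$ in three dimensions. Their original problem, with unoriented paths and Euclidean lengths, is not solved here, since we use both the orientation and the quadratic cost. We also do not prove (c) for light-tailed marks, or for all small $\eta$.

A closely related question comes from physics. When $d=1$, a path covering a fraction $\delta$ of the points is essentially a system of disjoint directed lines of density $\delta$. Kardar and Nelson \cite{KN} predicted that in a random medium the energy per unit length of such lines exceeds that of a single line by order $\delta$; see \cite{Kar} for a replica computation and \cite{MSK} for recent numerics. Theorem~\ref{thm-plane} proves this exponent for our model at zero temperature. Earlier rigorous results on many disjoint paths include \cite{JO}, which treats the solvable log-gamma polymer, and \cite{BGHH}, which finds the exponents for $k$ disjoint paths assuming curvature and tail estimates that are known in solvable models.

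Those estimates say that a lightest path of length $\ell$ has weight fluctuations of order $\ell^{1/3}$, as in \cite{Joh}. For comparison, in rotationally invariant first-passage percolation, which is not solvable, the recent papers \cite{BSS,AB} obtain $\ell^{1/2-c}$. We need the exponent $1/3$, and we prove it directly for our model from an identity at the point where two geodesics merge. Identities linking covariances to coalescence have been obtained by Gaussian integration by parts for the O'Connell--Yor polymer \cite{RSZZ} and the directed landscape \cite{GQX}; see also \cite{Zha}. Shear invariance, which we use throughout, is familiar from the randomly forced Burgers equation \cite{BCK,Bak}.

\medskip
\noindent{\bf Main ideas of the proofs.}
Consider the lightest paths from two starting points $x_1,x_2$ to a common endpoint. The derivative of the weight in $x_1$ is a sum of the forces that the first path exerts on its vertices. We integrate each force by parts with respect to the position of the vertex. All terms cancel except the one at the vertex where the two paths merge (Lemma~\ref{lem-merge}). As there is at most one such vertex, the difference of the two weights fluctuates by at most about $|x_1-x_2|^{1/2}$. In the plane the surviving term has a fixed sign, which makes the bound sharp. Balancing it against the cost $|x|^2/\ell$ of a displacement gives the transversal scale $\ell^{2/3}$ and the weight scale $\ell^{1/3}$. This is done in Section~\ref{sec-single}.

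For the upper bounds we follow the plan of \cite{DG}: a long light path must contain many short pieces which are unusually light, and there is a limited supply of these. In finite dimensions a first moment cannot measure the supply. Instead we let $a(\ell)$ be, up to a constant, the amount by which the expected optimal weight over $\ell$ steps exceeds $\lambda_c\ell$. If $a(\ell+2s)$ is well above $2a(s)$, then with reasonable probability \emph{every} path between two cubes of a suitable size is too heavy. The BK inequality then bounds the number of disjoint light pieces between these cubes. The resulting criterion, Proposition~\ref{prop-crit}, yields both upper bounds in Section~\ref{sec-upper}.

For the lower bound we find light paths of length $\ell\approx\eta^{-3/2}$ in disjoint tubes of width about $1/\eta$, and join them into one path. The details are in Section~\ref{sec-lower}.

\medskip
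\noindent{\bf Notation convention.}
Constants $c,C>0$ may depend on $d$, on $\varphi$ and on fixed exponents, and may change from line to line; numbered constants stay fixed. ``With high probability'' refers to $n\to\infty$ with all other parameters fixed. We write $F$ for the distribution function of $\xi$. We fix $C_0\ge1$ with $\P(|\xi|\le C_0)\ge1/2$ and call a point $u$ \emph{plain} if $|\xi_u|\le C_0$.

The integer $\ell$ is a large parameter. We write $X\prec b$ if $\|X\|_{L^k}\le C_{k,\eps}\,\ell^\eps b$ for all $k\ge1$ and $\eps>0$, uniformly in any other parameters. This relation is preserved by products and by maxima over polynomially many variables. It implies that $|X|\le\ell^\eps b$ outside an event whose probability is smaller than any power of $\ell$. By the Cauchy--Schwarz inequality, such events can be ignored in expectations of variables with polynomially bounded moments.

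We use two standard facts about a marked Poisson process $\Pi$ of intensity $\nu$. The \emph{Mecke formula} states that $\E\sum_{u\in\Pi}\Psi(u,\Pi)=\int\E\Psi(u,\Pi\cup\{u\})\,\nu(du)$, and similarly for sums over ordered pairs of distinct points \cite[Theorems 4.1 and 4.4]{LP}. The \emph{BK inequality} \cite{vdB} implies that if $\mathcal A$ is an increasing event depending on a bounded region, then $\mathcal A$ occurs on $k$ disjoint sets of points with probability at most $\P(\mathcal A)^k$.

\section{Fluctuations of a single light path}\label{sec-single}

\subsection{Preliminaries}

In this section the layers $\Pi_t$, $t\in\Z$, are independent marked Poisson processes on $\R^d$. For $s<t$ and arbitrary $x,y\in\R^d$, a \emph{path from $(x,s)$ to $(y,t)$} is a sequence $\gamma=(\gamma_s,\dots,\gamma_t)$ with $\gamma_s=x$, $\gamma_t=y$ and $\gamma_i\in\Pi_i$ for $s<i<t$. Its \emph{steps} are $v_i=\gamma_i-\gamma_{i-1}$, and its weight is
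\[
W(\gamma)=\tfrac12\sum_{s<i\le t}|v_i|^2+\sum_{s<i<t}\xi_{\gamma_i}.
\]
Let $T_{s,t}(x,y)$ be the least weight of such a path. The \emph{excess} of $\gamma$ is $W(\gamma)-T_{s,t}(x,y)$, and a \emph{geodesic} is a path of excess zero. Put
\[
\bar T_{s,t}(x,y)=T_{s,t}(x,y)-\frac{|x-y|^2}{2(t-s)},\qquad T_\ell=T_{0,\ell},\qquad \bar T_\ell=\bar T_{0,\ell}.
\]
Translating each layer $i$ by $p+iq$ preserves the law of the environment, maps geodesics to geodesics and does not change $\bar T$. We call this \emph{shear invariance}. It implies that the field $\bar T_{s,t}$ is stationary under translations of $(x,y)\in\R^{2d}$. The law is also invariant under time reversal.

\begin{lemma}\label{lem-crude}
There is a random variable $1\le\Lambda\prec1$ such that the following hold for all $0\le s<t\le\ell$ and $|x|,|y|\le\ell^2$.
\begin{enumerate}
\item[(i)] Geodesics from $(x,s)$ to $(y,t)$ exist, and $|\bar T_{s,t}(x,y)|\le\ell\Lambda$. The layer $\Pi_t$ has a point within distance $\Lambda$ of the origin, and $|\xi_u|\le\Lambda$ for all $u\in\Pi_t$ with $|u|\le\ell^2$.
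\item[(ii)] If a path from $(x,s)$ to $(y,t)$ has excess at most $1$, then each of its steps is within $\Lambda$ of $\bar v=(y-x)/(t-s)$.
\item[(iii)] Deleting one point increases $T_{s,t}(x,y)$ by at most $\Lambda$.
\item[(iv)] If $|x|\le\ell^{3/2}$ and $|z|>\ell^2$, then $T_\ell(x,z)\ge c\ell^3-\ell\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\ge C_0$ be the least integer with the following two properties for all $0\le t\le\ell$. Every ball $B(z,R+|z|/\ell^3)$ contains two plain points of $\Pi_t$, and every $u\in\Pi_t$ has $|\xi_u|\le R+|u|/\ell^3$. A union bound over unit cubes gives $\P(R>u)\le C_k\ell^{3d+1}u^{-k}$ for every $k$. Hence $R\prec1$. We take $\Lambda=CR^2\log\ell$.

If $\gamma$ deviates from the straight line between its endpoints by a maximal distance $D$, then
\[
W(\gamma)-\frac{|x-y|^2}{2(t-s)}=\tfrac12\sum|v_i-\bar v|^2+\sum\xi_{\gamma_i}\ge\frac{D^2}{4\ell}-C\ell R .
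\]
For a path that follows the line through plain points, the same quantity is at most $C\ell R^2$. This proves (i). It also shows that $D\le C\ell R$ if $\gamma$ has excess at most $1$, so that $R+|z|/\ell^3\le CR$ on the convex hull of $\gamma$.

Now compare such a $\gamma$, on a time interval $[i,j]$, with a straight path through plain points. If $\bar v_{ij}$ is the mean step of $\gamma$ on $[i,j]$, we get
\[
\sum_{i<m\le j}|v_m-\bar v_{ij}|^2\le C(j-i)R^2 .
\]
So the mean step on either half of $[i,j]$ is within $CR$ of $\bar v_{ij}$. Halving $O(\log\ell)$ times gives (ii). Any vertex of a geodesic can be replaced by a different plain point within $CR$ of the midpoint of its neighbours, at cost at most $CR^2$. This gives (iii). Finally, a path as in (iv) with $D'=\max|\gamma_i|>\ell^2$ has weight at least $(D'-\ell^{3/2})^2/2\ell-\ell R-D'/\ell^2$.
\end{proof}

Since the marks have a density, the geodesic between fixed endpoints is almost surely unique. Locally $\bar T_\ell$ is a minimum of finitely many smooth functions. Where the geodesic $\gamma$ is unique, writing $k_t=v_{t+1}-v_t$, we have
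\begin{equation}\label{eq-grad}
\nabla_x\bar T_\ell=\bar v-v_1=\sum_{0<t<\ell}\Big(1-\frac t\ell\Big)k_t,\qquad
\nabla_y\bar T_\ell=v_\ell-\bar v=\sum_{0<t<\ell}\frac t\ell\,k_t .
\end{equation}
By (ii), each $\bar T_{s,t}$ is therefore $\Lambda$-Lipschitz in each variable for $|x|,|y|\le\ell^2$.

We shall often \emph{glue} a path ending at $(z,t)$ to a path starting there, by replacing $z$ with the nearest point of $\Pi_t$. Suppose that both paths are independent of $\Pi_t$. Then the displacement of $z$ is symmetric and independent of them. So gluing adds exactly $C_1=\E\xi+\E\,\mathrm{dist}(0,\Pi_0)^2$ to the expected total weight. In particular, with $\mu_\ell=\E T_\ell(0,0)$, the sequence $\mu_\ell+C_1$ is subadditive. We define
\begin{equation}\label{eq-lambda}
\lambda_c=\lim_{\ell\to\infty}\frac{\mu_\ell}{\ell},\qquad a(\ell)=\mu_\ell+C_1-\lambda_c\ell\ \ge0 .
\end{equation}
Finiteness of $\lambda_c$ is part of Proposition~\ref{prop-upper} below.

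\subsection{An identity at the merging point}

Fix $x_1\ne x_2$ and $y$, and let $\gamma^i$ be the geodesic from $(x_i,0)$ to $(y,\ell)$. Put
\[
\Delta=\bar T_\ell(x_1,y)-\bar T_\ell(x_2,y),\qquad \tau=\min\{t:\gamma^1_t=\gamma^2_t\}\in[1,\ell].
\]
By uniqueness the two geodesics agree from time $\tau$ on, and we write $\gamma_t$ for their common position. For a common interior vertex $u$, deleting $u$ increases both $T_\ell(x_1,y)$ and $T_\ell(x_2,y)$. Let $m(u)$ be the smaller of the two increases. Define
\[
Q=m(\gamma_\tau)\,(\gamma^1_{\tau-1}-\gamma^2_{\tau-1})\quad\text{if }\tau<\ell,\qquad Q=0\quad\text{if }\tau=\ell .
\]
The two geodesics take the same step after time $\tau$. So Lemma~\ref{lem-crude} gives $|Q|\le4\Lambda^2$ when the endpoints have norm at most $\ell^2$.

\begin{lemma}\label{lem-merge}
For every $\ell\ge1$ and every polynomial $g$,
\begin{align}
\E\big[g(\Delta)\,\nabla_x\bar T_\ell(x_1,y)\big]&=\E\big[g'(\Delta)\,(1-\tau/\ell)\,Q\big],\label{eq-wx}\\
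\E\big[g(\Delta)\,\nabla_y\bar T_\ell(x_1,y)\big]&=\E\big[g'(\Delta)\,(\tau/\ell)\,Q\big].\label{eq-wy}
\end{align}
\end{lemma}

\begin{proof}
Let $k_t$ refer to $\gamma^1$. By \eqref{eq-grad} it suffices to show, for $0<t<\ell$, that
\begin{equation}\label{eq-wt}
\E[g(\Delta)k_t]=\E[g'(\Delta)Q;\ \tau=t].
\end{equation}
All these variables have finite moments, by Lemma~\ref{lem-crude} with a larger $\ell$ if necessary. Define
\begin{equation}\label{eq-f}
f_i(z)=T_\ell(x_i,y)-T_{0,t}(x_i,z)-T_{t,\ell}(z,y),\qquad \vartheta=f_1\wedge f_2 .
\end{equation}
Add to layer $t$ a point at $z$ with mark $q$. This lowers $T_\ell(x_i,y)$ by $U_i(z)=(f_i(z)-q)^+$, and the new geodesic from $x_i$ uses the point when $q<f_i(z)$ and avoids it when $q>f_i(z)$. If the new $\gamma^1$ uses it, then the new $k_t$ equals $\nabla f_1(z)$, for almost every $z$. By the Mecke formula,
\[
\E[g(\Delta)k_t]=\E\iint g(\Delta-U_1+U_2)\,\nabla U_1\,dz\,\varphi(q)\,dq .
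\]

For fixed $q$ and a fixed environment, $U_1$ and $U_2$ are compactly supported Lipschitz functions of $z$. Write $U_1=(U_1-U_2)^++U_1\wedge U_2$. If $G'=g$, the first summand contributes the integral of the gradient of $G(\Delta)-G(\Delta-(U_1-U_2)^+)$, which is zero. Integrating the second summand by parts gives
\begin{equation}\label{eq-parts}
\E[g(\Delta)k_t]=\E\iint(\vartheta-q)^+\,g'(\Delta-U_1+U_2)\,\nabla(f_1-f_2)\,dz\,\varphi(q)\,dq .
\end{equation}

For almost every $z$ we have $\nabla(f_1-f_2)(z)=p_1-p_2$, where $p_i$ is the position at time $t-1$ of the geodesic from $(x_i,0)$ to $(z,t)$. If $q<\vartheta(z)$, then both new geodesics use the added point, and its value of $m$ is $\vartheta(z)-q$. They merge at that point precisely when $p_1\ne p_2$. So the Mecke formula, read backwards, turns \eqref{eq-parts} into \eqref{eq-wt}.
\end{proof}

\begin{lemma}\label{lem-holder}
We can enlarge $\Lambda$, keeping $\Lambda\prec1$, so that for all $0\le s<t\le\ell$ and all $x,x',y,y'$ of norm at most $\ell^2$,
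\[
|\bar T_{s,t}(x,y)-\bar T_{s,t}(x',y')|\le\Lambda\,\big(1+|x-x'|+|y-y'|\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $x_1$ move away from $x_2$ along a segment, and let $u(\rho)=\E\Delta^{2k}$ when $|x_1-x_2|=\rho$. This function is absolutely continuous and $u(0)=0$. By \eqref{eq-wx} and H\"older's inequality,
\[
u'\le4k^2\,\E\big[\Delta^{2k-2}|Q|\big]\le16k^2\,\|\Lambda^2\|_{L^k}\,u^{1-1/k}.
\]
Hence $u(\rho)^{1/k}\le16k\|\Lambda^2\|_{L^k}\,\rho$, which says that $\Delta\prec|x_1-x_2|^{1/2}$. The same argument applies on every time interval $[s,t]\subset[0,\ell]$, and to the second variable by time reversal. Take the maximum over $s,t$ and over integer endpoints, and extend to all endpoints by the Lipschitz bound.
\end{proof}

\begin{proposition}\label{prop-upper}
The constant $\lambda_c$ is finite and $a(\ell)\prec\ell^{1/3}$. The geodesic $\gamma$ from $(0,0)$ to $(0,\ell)$ satisfies $\max_t|\gamma_t|\prec\ell^{2/3}$. Moreover there is a random variable $\Sigma\prec\ell^{1/3}$ such that
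\begin{align}
|\bar T_\ell(x,y)-\lambda_c\ell|&\le\Sigma&&\text{for all }|x|,|y|\le\ell^2,\label{eq-two}\\
T_\ell(x,y)-\lambda_c\ell&\ge-\Sigma&&\text{for all }|x|\le\ell^{3/2},\ y\in\R^d.\label{eq-one}
\end{align}
\end{proposition}

\begin{proof}
Write $T=T_\ell(0,0)$ and $S_t=T_{0,t}(0,0)+T_{t,\ell}(0,0)$. We may ignore the event $\Lambda>\ell$, and off this event $|\gamma_t|\le\ell^2$. We split $\gamma$ at time $t$, and compare it with the best path through the point of $\Pi_t$ nearest to the origin. Lemma~\ref{lem-holder} gives
\[
\frac{2|\gamma_t|^2}{\ell}-2\Lambda(1+|\gamma_t|)^{1/2}-\Lambda\ \le\ T-S_t\ \le\ C\Lambda^2 .
\]
Therefore $|\gamma_t|\le C\Lambda\ell^{2/3}$ and $|T-S_t|\le C\Lambda^2\ell^{1/3}$. In particular $|\mu_{2\ell}-2\mu_\ell|\prec\ell^{1/3}$. Summing this along $\ell,2\ell,4\ell,\dots$ shows that $\lambda_c$ is finite and that $a(\ell)\prec\ell^{1/3}$.

To bound $T-\E T$ we compare $T$ with a distant translate, as in \cite{Cha}. Let $w=\ell^{2/3+\eps}$. Let $T^*$ be the minimum of $\ell^2$ and the least weight of a path from $(0,0)$ to $(0,\ell)$ inside $B(0,w)$. By the bound on $\gamma$ we have $T-T^*\prec1$. Let $T^{**}$ be the same quantity translated by a vector of length $3w$. It is an independent copy of $T^*$, and $T^*-T^{**}\prec w^{1/2}$ by Lemma~\ref{lem-holder}. Jensen's inequality gives $T^*-\E T^*\prec w^{1/2}$. As $\eps$ is arbitrary, $T-\lambda_c\ell\prec\ell^{1/3}$.

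Now \eqref{eq-two} follows from shear invariance, a maximum over integer endpoints and the Lipschitz bound. Together with Lemma~\ref{lem-crude}(iv) it gives \eqref{eq-one}.
\end{proof}

\subsection{The matching estimate in the plane}

In this subsection $d=1$. Take $x_1=x>0$ and $x_2=y=0$. Geodesics with a common endpoint are ordered, since uncrossing two crossing steps lowers the sum of their squares. Hence $Q\ge0$ and $(f_1-f_2)'\ge0$. By \eqref{eq-wt} and \eqref{eq-parts},
\begin{equation}\label{eq-EQ}
\E Q=\sum_{0<t<\ell}\E\iint(\vartheta-q)^+(f_1-f_2)'\,dz\,\varphi(q)\,dq .
\end{equation}
Fix $0<\kappa<1/100$ and put $K=\ell^\kappa$. Here $o(1)$ refers to $\ell\to\infty$ and is uniform in $x$. We first show that the merging is not degenerate.

\begin{lemma}\label{lem-Q}
For large $\ell$ and all $1\le x\le\ell^{2/3}$ we have $\E Q\ge\frac12K^{-10}$.
\end{lemma}

\begin{proof}
Let $\delta=K^{-4}$, $\delta'=K^{-6}$ and $j=\lceil\log\ell\rceil$. A \emph{competitor} is a path from $(x_1,0)$ or $(x_2,0)$ to $(0,\ell)$ with excess at most $\delta$. Let $\mathcal G$ be the event that all steps of all competitors have length at most $K$, and that for each $t\in\{\tau-1,\tau\}$ with $0<t<\ell$ every competitor passes through $\gamma^1_t$ or $\gamma^2_t$.

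\smallskip
\noindent\emph{Step 1: $\P(\mathcal G)=1-o(1)$.}
The condition on the steps holds with probability $1-o(1)$ by Lemma~\ref{lem-crude}. We assume it and discard three more events.

The first is that $\tau+j<\ell$ and all of $\gamma_{\tau+1},\dots,\gamma_{\tau+j}$ have $F(\xi)\le K^{-2}$. Count the sequences of $j$ such points in consecutive layers which start in $[-\ell^2,\ell^2]$ and have steps at most $K$. Their expected number is at most $2\ell^3(2/K)^{j-1}=o(1)$.

The second is that for some $1\le i\le j$ with $\tau+i<\ell$, the point $u=\gamma_{\tau+i}$ has $F(\xi_u)>K^{-2}$ and $m(u)\le\delta$. Let $\mathcal Z$ be the set of $z$ for which the geodesics from $x_1$ and $x_2$ to $(z,t)$ first meet at time $t-i$. By the Mecke formula,
\[
\P(\tau+i=t)=\E\int_{\mathcal Z}F(\vartheta(z))\,dz .
\]
Imposing the two conditions on $u$ replaces $F(\vartheta)$ by at most $\delta\|\varphi\|_\infty\mathbf 1\{F(\vartheta)>K^{-2}\}\le C\delta K^2F(\vartheta)$. Summing over $t$ and $i$ bounds the probability by $Cj\delta K^2=o(1)$.

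The third is that some competitor uses a Poisson point in layer $\tau-1$ or $\tau$ which is on neither geodesic and lies within $3jK$ of $\gamma_\tau$. Deleting this point changes neither geodesic, and its mark lies in $[f_i,f_i+\delta]$ for $i=1$ or $2$. By the Mecke formula the expected number of such points is at most $CjK\delta=o(1)$.

Off the first two events there is $0\le i\le j$ such that every competitor passes through $\gamma_{\tau+i}$: this is either the endpoint or a point with $m>\delta$. At times $\tau-1$ and $\tau$ every competitor is then within $3jK$ of $\gamma_\tau$. So off the third event $\mathcal G$ holds.

\smallskip
\noindent\emph{Step 2: splitting $\mathcal G$ according to $D=\gamma^1_{\tau-1}-\gamma^2_{\tau-1}>0$.}
By shear invariance,
\begin{equation}\label{eq-gap}
\E[\gamma^1_{\ell-1}-\gamma^2_{\ell-1}]=x/\ell .
\end{equation}
Thus $\P(\tau=\ell,\,D>\delta')\le x/(\ell\delta')=o(1)$. On $\mathcal G\cap\{\tau<\ell\}$ we have $m(\gamma_\tau)\ge\delta$, and so
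\[
\P(\mathcal G,\ \tau<\ell,\ D>\delta')\le K^{10}\,\E Q .
\]

It remains to treat $\mathcal G\cap\{D\le\delta'\}$. Since $x\ge1$, here $t=\tau-1$ satisfies $0<t<\ell$. Let $u_i=\gamma^i_t$ have mark $q_i$, and define $f_i$ and $\vartheta$ by \eqref{eq-f} in the environment with $u_1$ and $u_2$ deleted. On $\mathcal G$ we have $f_i(u_i)\ge q_i+\delta$. Moving the vertex $u_i$ of $\gamma^i$ by at most $\delta'$ changes its weight by at most $2K\delta'+\delta'^2\le\delta/4$. Hence $f_i\ge f_i(u_i)-\delta/4$ on $[u_2,u_1]$. Since $\gamma^1$ prefers $u_1$ and $\gamma^2$ prefers $u_2$,
\[
-\delta/4\le f_2(u_1)-f_2(u_2)\le q_1-q_2\le f_1(u_1)-f_1(u_2)\le\delta/4 .
\]
It follows that $q_1\le\vartheta(z)-\delta/2$ for all $z\in[u_2,u_1]$. Also, given $q_1$, the mark $q_2$ lies in an interval of length $\int_{u_2}^{u_1}(f_1-f_2)'\,dz$. The Mecke formula for pairs now gives
\begin{align*}
\P(\mathcal G,\ D\le\delta')&\le C\sum_t\E\iint_{0<u_1-u_2\le\delta'}\int_{u_2}^{u_1}F(\vartheta-\delta/2)\,(f_1-f_2)'\,dz\,du_1\,du_2\\
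&\le C\delta'^2\sum_t\E\int F(\vartheta-\delta/2)\,(f_1-f_2)'\,dz\ \le\ \frac{C\delta'^2}{\delta}\,\E Q,
\end{align*}
where the last inequality uses \eqref{eq-EQ}. Altogether $1-o(1)\le(K^{10}+1)\,\E Q$.
\end{proof}

\begin{proposition}\label{prop-lower}
If $d=1$, then $a(\ell)=\ell^{1/3+o(1)}$.
\end{proposition}

\begin{proof}
Only the lower bound remains. Let $w=\ell^{2/3}$ and $1\le x\le w$. By \eqref{eq-wx},
\[
\tfrac12\,\tfrac{d}{dx}\E\Delta^2=\E Q-\mathcal R,\qquad\text{where }\mathcal R=\E[(\tau/\ell)Q].
\]
We bound $\mathcal R$ by averaging over the endpoint. Put $\Delta(y)=\bar T_\ell(x,y)-\bar T_\ell(0,y)$ and $V(y)=\bar T_\ell(x,y)-\bar T_\ell(x,w)$. By \eqref{eq-wy} and shear invariance, $\mathcal R=\E[\Delta(y)V'(y)]$ for every $y$. Integrating by parts over $[0,w]$,
\[
w\mathcal R=-\E[\Delta(0)V(0)]-\E\int_0^wV(y)\Delta'(y)\,dy .
\]
By Lemma~\ref{lem-holder}, $|V|\le\Lambda\sqrt{2w}$ and $|\Delta(0)|\le\Lambda\sqrt{2x}$. By \eqref{eq-grad}, $\Delta'(y)=x/\ell-(\gamma^1_{\ell-1}-\gamma^2_{\ell-1})$, where the geodesics now end at $y$. Their ordering and \eqref{eq-gap} give $\E|\Delta'(y)|\le2x/\ell$. As $|\Delta'|\le2\Lambda$, we also get $\E[\Lambda|\Delta'(y)|]\le3Kx/\ell$. Therefore
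\[
\mathcal R\le CK\big(\sqrt{x/w}+x\sqrt w/\ell\big)\le CK\sqrt{x/w}.
\]
For $x\le x_0=K^{-24}w$ this is at most $CK^{-11}$. So by Lemma~\ref{lem-Q}, at $x=x_0$ we have $\E\Delta^2\ge cK^{-10}x_0$. Lemma~\ref{lem-holder} gives $\E\Delta^4\le Kx_0^2$, and thus
\[
\E|\Delta|\ge\frac{(\E\Delta^2)^{3/2}}{(\E\Delta^4)^{1/2}}\ge K^{-16}\sqrt{x_0}=K^{-28}\ell^{1/3}.
\]

Finally, go from $(0,0)$ to $(0,2\ell)$ by gluing two geodesics at the better of $(0,\ell)$ and $(x_0,\ell)$. The second option exceeds the first by $x_0^2/\ell+\Delta_1+\Delta_2$, where $\Delta_1,\Delta_2$ are independent copies of the centered variable $\Delta$. Hence
\[
0\le a(2\ell)\le2a(\ell)+\frac{x_0^2}{\ell}-\tfrac12\E|\Delta_1+\Delta_2|\le2a(\ell)+K^{-48}\ell^{1/3}-\tfrac12K^{-28}\ell^{1/3}.
\]
Since $K=\ell^\kappa$ with $\kappa$ arbitrarily small, the proposition follows.
\end{proof}

\section{Proof of the upper bounds}\label{sec-upper}

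We first reduce the problem to a bounded region. Fix $\lambda'$ with $|\lambda'-\lambda_c|\le1$, fix $0<r\le\ell$, and let $I=[-r/2,r/2]^d$. A \emph{crossing} is a path from time $0$ to time $\ell$ which starts in $I$ and stays in $B(0,\ell^2)$. Its \emph{surplus} is $(\lambda'(\ell-1)-W(\gamma))^+$. Crossings are \emph{disjoint} if they share no interior vertex. Let $Z$ be the largest total surplus of a family of disjoint crossings. The size of such a family is at most the number of points of $\Pi_1$ in $B(0,\ell^2)$. By \eqref{eq-one}, $Z$ has polynomially bounded moments.

\begin{lemma}\label{lem-reduce}
If $\ell$ is large and $\lambda<\lambda'$, then with high probability
\[
(\lambda'-\lambda)\,L(n,\lambda)\le n^{d+1}\Big(\frac{2\,\E Z}{\ell r^d}+\ell^{-10d}\Big).
\]
\end{lemma}

\begin{proof}
If $A(\pi)\le\lambda$, then $(\lambda'-\lambda)\,len(\pi)\le\sum_{e\in\pi}(\lambda'-W_e)$, and we bound this sum. Divide the layers into slabs of $\ell-1$ consecutive layers, with fewer than $\ell$ left over. A \emph{segment} is a subpath $(u_1,\dots,u_\ell)$ of $\pi$ whose first $\ell-1$ vertices traverse a slab. An edge outside the segments either starts in a leftover layer or is among the first or last $\ell$ edges of $\pi$. As $\lambda'-W_{(u,v)}\le|\lambda'|+|\xi_u|$, these edges contribute $o(n^{d+1})$ with high probability, uniformly in $\pi$.

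Cover the torus by $\lceil n/r\rceil^d$ cubes of side $r$, and assign each segment to a cube containing $u_1$. If a segment gets farther than $\ell^2$ from the center of its cube, the quadratic part of its weight is at least $\ell^3/3$. Its contribution is then at most $\sum_{i<\ell}|\xi_{u_i}|\mathbf 1\{|\xi_{u_i}|>\ell\}$. Since $\pi$ is self-avoiding, all such segments together contribute at most $\frac12n^{d+1}\ell^{-10d}$ with high probability.

Any other segment has the same weight as the crossing $(u_1,u_1,u_2,\dots,u_\ell)$ in a translate of the region above. Distinct segments give disjoint crossings. So those assigned to one slab and one cube contribute at most a copy of $Z$. The sum of these copies over the cubes has second moment $O(n^{2d})$, and different slabs are independent. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dim}(a)]
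Take $r=1$ and $\lambda<\lambda'<\lambda_c$. By \eqref{eq-one}, $\P(Z>0)$ is smaller than any power of $\ell$, so $\E Z\to0$ as $\ell\to\infty$. Now apply Lemma~\ref{lem-reduce}.
\end{proof}

Above $\lambda_c$, we bound $\E Z$ in terms of the growth of $a$. The use of the BK inequality to limit the number of disjoint near-optimal paths appears, for solvable models, in \cite{BHS}.

\begin{proposition}\label{prop-crit}
There is a constant $C_2$ with the following property. Let $\eps>0$, let $\ell$ be large given $\eps$, and let $1\le s\le\ell$. Suppose that
\[
h:=a(\ell+2s)-2a(s)\ge C_2,
\]
and put $H=h+a(s)$. Then with high probability
\[
L\Big(n,\ \lambda_c+\frac h{16\ell}\Big)\le n^{d+1}\,\frac{\ell^{2/3+\eps}}{h^2}\Big(\frac{\ell H}{s^2h^2}\Big)^{d/2}.
\]
\end{proposition}

\begin{proof}
Take $C_2=16(1+|C_1|+|\lambda_c|)$, and set
\[
r=\sqrt{sh/4d},\qquad w=2\sqrt{\ell H},\qquad\lambda'=\lambda_c+h/8\ell .
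\]
Since $h\le H\le a(\ell+2s)\prec\ell^{1/3}$, we have $r\le w\le\ell$. Cover $\R^d$ by the $2d$ half-spaces $\{\pm y_i\ge2w\}$ and by at most $C(w/r)^d$ cubes of side $r$ meeting $[-2w,2w]^d$. Write $T(I,J)=\inf\{T_\ell(x,y):x\in I,\ y\in J\}$. We claim that every set $J$ of the cover satisfies
\begin{equation}\label{eq-heavy}
\E\,T(I,J)\ge\lambda_c\ell+h/2 .
\end{equation}

Suppose first that $J$ is a cube. Take an optimal path for $T(I,I)$, join its ends to $(0,-s)$ and $(0,\ell+s)$ by geodesics, and glue. The two geodesics use new layers, so each has expected weight at most $\mu_s+dr^2/8s$. Hence
\[
\mu_{\ell+2s}\le\E\,T(I,I)+2\big(\mu_s+dr^2/8s+C_1\big),
\]
that is, $\E\,T(I,I)\ge\lambda_c\ell+h-C_1-h/16$. Since $T_\ell\ge\bar T_\ell$, shear invariance gives $\E\,T(I,J)\ge\E\,T(I,I)-dr^2/2\ell$. As $dr^2/2\ell\le h/8$, this proves \eqref{eq-heavy} for cubes.

For the half-spaces, let $P_t=\inf_yT_t(0,y)$. Take an optimal path for $P_t$, ending at $(y,t)$, and the lightest path from time $t+s$ to time $t+s+\ell$ that starts in $y+I$. Join them by a geodesic and glue. This gives
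\[
\E P_{t+s+\ell}\le\E P_t+\mu_s+dr^2/8s+\E\,T(I,\R^d)+2C_1 .
\]
By \eqref{eq-one}, $\liminf\E P_t/t\ge\lambda_c$. Iterating the last display therefore yields
\[
\E\,T(I,\R^d)\ge\lambda_c\ell-a(s)-C_1-h/32\ge\lambda_c\ell-H .
\]
Let $J=\{y\cdot\mathbf e\ge2w\}$, with $\mathbf e$ a signed coordinate vector. By shear invariance the field $T_\ell(x,y+w\mathbf e)$ has the same law as $T_\ell(x,y)+w(y-x)\cdot\mathbf e/\ell+w^2/2\ell$. The middle term is nonnegative when $x\in I$ and $y\cdot\mathbf e\ge w$. So $\E\,T(I,J)\ge\lambda_c\ell-H+2H$, and \eqref{eq-heavy} is proved.

Put $X=T(I,J)-\lambda_c\ell$ and $\sigma=\ell^{1/3+\eps/4}$. The set $J$ contains a point of norm at most $Cw$, so $X\prec\ell^{1/3}$ by \eqref{eq-two} and \eqref{eq-one}. Then \eqref{eq-heavy} gives $h/2\le h/4+\sigma\,\P(X\ge h/4)+1$, and hence
\[
\P(X\ge h/4)\ge h/8\sigma .
\]
A crossing that ends in $J$ has surplus at most $(h/4-X)^+$. Let $N_J$ be the largest number of disjoint crossings with positive surplus that end in $J$. The event $N_J\ge1$ is increasing, so by the BK inequality
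\[
\P(N_J\ge k)\le(1-h/8\sigma)^k .
\]
Thus $\E N_J\le8\sigma/h$ and $\E[N_J(h/4-X)^+]\le\sigma\,\E N_J+1\le C\sigma^2/h$. Summing over the cover gives $\E Z\le C(w/r)^d\sigma^2/h$. We insert this in Lemma~\ref{lem-reduce} with $\lambda'-\lambda=h/16\ell$. The term $\ell^{-10d}$ is negligible, and we obtain $L(n,\lambda)\le Cn^{d+1}(w/r^2)^d\sigma^2/h^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-plane}: upper bound]
Fix a small $\kappa>0$ and take $s=\lfloor\ell^{1-\kappa}\rfloor$. By Proposition~\ref{prop-lower}, both $h$ and $H$ equal $\ell^{1/3+o(1)}$ as $\ell\to\infty$. By Proposition~\ref{prop-crit}, with high probability
\[
L(n,\lambda_c+\eta_\ell)\le n^2\,\ell^{-2/3+\kappa+o(1)},\qquad\text{where }\eta_\ell=\ell^{-2/3+o(1)}.
\]
Given a small $\eta$, let $\ell=\lfloor\eta^{-3/2+\kappa}\rfloor$. Then $\eta\le\eta_\ell$, and by monotonicity $L(n,\lambda_c+\eta)\le n^2\eta^{1-3\kappa}$ with high probability.
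\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-dim}(c)]
We first show that
\begin{equation}\label{eq-superlog}
a(\ell)\ge c(\log\ell)^{1/\alpha}\quad\text{for large }\ell .
\end{equation}
Let $u=(\frac12\log\ell)^{1/\alpha}$. With probability at least $c$, the layer $\Pi_\ell$ has a point in $B(0,\sqrt\ell)$ with mark at most $-u$. Let $v$ be such a point if there is one, and otherwise the point nearest to the origin. Joining $(0,0)$ and $(0,2\ell)$ to $(v,\ell)$ by geodesics gives
\[
\mu_{2\ell}\le2\mu_\ell+\E\big[|v|^2/\ell+\xi_v\big]\le2\mu_\ell+C-cu .
\]
So $0\le a(2\ell)\le2a(\ell)+C-cu$, which proves \eqref{eq-superlog}.

Choose $\frac12<\theta<2^{-\alpha}$ with $\beta<(\theta-\frac12)d-\frac23$, and choose $2<B<\theta^{-1/\alpha}$. There are infinitely many $m$ with $a(m)\ge B\,a(\lfloor m^\theta\rfloor)$. Otherwise iteration would give $a(m)\le C(\log m)^{\log B/\log(1/\theta)}$, contradicting \eqref{eq-superlog}. For such an $m$ put $s=\lfloor m^\theta\rfloor$ and $\ell=m-2s$. Then $h\ge(B-2)a(s)$, so $H\le Ch$, and $h\to\infty$ along this sequence. By Proposition~\ref{prop-crit}, with high probability
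\[
L(n,\lambda_c+1/\ell)\le Cn^{d+1}\ell^{2/3+\eps}(\ell/s^2)^{d/2}\le Cn^{d+1}\ell^{2/3+\eps-(\theta-1/2)d}.
\]
For small $\eps$ and large $\ell$ this is at most $n^{d+1}\eta^\beta$ with $\eta=1/\ell$.
\end{proof}

The tail hypothesis was used only through \eqref{eq-superlog}. Part (c) therefore holds for any mark distribution satisfying that bound.

\section{Proof of the lower bound}\label{sec-lower}

We prove Theorem~\ref{thm-dim}(b), whose case $d=1$ is the lower bound in Theorem~\ref{thm-plane}. Fix $0<\kappa<1/10$ and a large $\ell$, and let $w=\ell^{2/3+\kappa}$.

\subsection{A large number of vertex-disjoint light paths}

Place $N=\lfloor n/3w\rfloor^d$ \emph{centers} $z_1,\dots,z_N$ on a grid of spacing $3w$ in the torus, ordered so that consecutive centers are neighbours. Divide the layers $0,\dots,n-1$ into slabs of $\ell$ consecutive layers, leaving between $\ell$ and $2\ell$ layers over at the end. A \emph{block} is a pair consisting of a center $z_i$ and a slab. Call it \emph{good} if the successive layers of the slab contain points $u_0,\dots,u_{\ell-1}\in B(z_i,w)$ such that $u_0,u_{\ell-1}\in B(z_i,\ell^\kappa)$ and
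\[
\sum_{0\le t<\ell}\xi_{u_t}+\tfrac12\sum_{0<t<\ell}|u_t-u_{t-1}|^2\le\lambda_c\ell+\ell^{1/3+\kappa}.
\]

\begin{lemma}\label{lem-blocks}
For large $\ell$, the blocks are good independently, each with probability at least $1-\ell^{-20}$.
\end{lemma}

\begin{proof}
Different blocks depend on disjoint regions, and for large $n$ we may compute the probability in $\R^d$ with $z_i=0$. Let $u_1,\dots,u_{\ell-1}$ be the interior vertices of the geodesic from $(0,0)$ to $(0,\ell)$, and let $u_0$ be the point of $\Pi_0$ nearest to the origin. By Lemma~\ref{lem-crude}, the points $u_0$, $u_1$ and $u_{\ell-1}$ are within $\Lambda$ of the origin. Proposition~\ref{prop-upper} gives the remaining conditions.
\end{proof}

\subsection{Joining the light paths into a long one}

We now choose, in each layer $t$, distinct points $u(1,t),\dots,u(N,t)$. If $(i,t)$ belongs to a good block, we use the point supplied by that block. All other pairs $(i,t)$ are called \emph{free}. By Lemma~\ref{lem-blocks}, with high probability there are at most $2\ell^{-20}Nn$ free pairs.

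Let $\rho(i,t)$ be the least integer $\rho\ge w$ such that $B(z_i,\rho)$ contains at least $(4\rho/w)^d$ plain points of layer $t$, truncated at $n/4$. As $w$ is large, $\P(\rho(i,t)>u)\le\mathrm e^{-cu}$ for $u\ge w+1$. So with high probability the truncation is never used. In each layer we treat the free pairs in increasing order of $\rho(i,t)$, and let $u(i,t)$ be an unused plain point in $B(z_i,\rho(i,t))$. Such a point exists. Indeed, each point already used in this ball belongs to a center within $2\rho(i,t)$ of $z_i$, and there are fewer than $(4\rho(i,t)/w)^d$ such centers.

\begin{proof}[Proof of Theorem~\ref{thm-dim}(b)]
The sequence
\[
\pi=\big(u(1,0),\dots,u(1,n-1),\ u(2,0),\dots,u(2,n-1),\ \dots,\ u(N,n-1)\big)
\]
is a self-avoiding path in $\mathcal W_n$ of length $Nn-1$. An edge between two good blocks has length at most $2\ell^\kappa$. An edge with a free endpoint has length at most $C\rho(i,t)$ for one of its free endpoints $(i,t)$. The latter case includes the edges between different centers, since the last layer is left over. Therefore
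\[
\sum_{e\in\pi}(W_e-\lambda_c)\le\frac{Nn}{\ell}\big(\ell^{1/3+\kappa}+2\ell^{2\kappa}\big)+C\sum_{(i,t)\text{ free}}\rho(i,t)^2 .
\]
The layers are independent, so Chebyshev's inequality gives $\sum_{i,t}\rho(i,t)^4\le Cw^4Nn$ with high probability. By the Cauchy--Schwarz inequality, the sum over free pairs is then at most $Cw^2\ell^{-10}Nn$. Hence, with high probability,
\[
A(\pi)\le\lambda_c+2\ell^{-2/3+\kappa}\qquad\text{and}\qquad len(\pi)\ge c\,n^{d+1}\ell^{-(2/3+\kappa)d}.
\]
Given a small $\eta$, take the least $\ell$ with $2\ell^{-2/3+\kappa}\le\eta$. If $\kappa$ is small enough in terms of $\eps$, then $len(\pi)\ge n^{d+1}\eta^{d+\eps}$. This completes the proofs of Theorems~\ref{thm-plane} and~\ref{thm-dim}.
\end{proof}

\end{document}
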